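\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1:}\ }
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\par\nobreak\smallskip}
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Energy quantization for scaling invariant\\ variational problems, and its limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the energy identity and the no-neck property for every smooth elliptic scaling invariant Lagrangian of order $m$ in dimension $2m$, with values in any closed manifold. No conformal or rotational invariance and no antisymmetric potential is assumed. The proof also shows that weak critical points are smooth. We then show that quantization for intrinsic biharmonic maps stops there. In dimension $4$, any amount of energy can be lost if the Hessian is bounded only in weak $L^2$. In every higher dimension, the energy identity fails for smooth maps bounded in $W^{2,2}$.
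\end{abstract}

\section*{Introduction}

Let $N$ be a closed smooth submanifold of $\R^k$, with nearest point projection $\Pi$. Fix $m\ge1$, put $n=2m$, and let $B_1$ be the unit ball of $\R^n$. For $u\in W^{m,2}(B_1,N)$ we consider
$$E(u)=\int_{B_1}L(x,u,\nabla u,\dots,\nabla^m u)\,dx .$$
The Dirichlet energy in dimension $2$ is of this form. So are, in dimension $4$, the extrinsic and intrinsic bi-energies $\int|\Delta u|^2$ and $\int|\tau(u)|^2$, where $\tau(u)=(\Delta u)^T$ is the tension field. These functionals are invariant under dilations, so sequences of critical points can concentrate. {\it Energy quantization} is the statement that the energy which disappears is entirely carried by finitely many rescaled entire solutions. Laurain and Rivi\`ere \cite{LR1} proved it for biharmonic maps and expected it to extend to problems of higher order. Our purpose is to find out how far it extends.

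Give $\nabla^ju$ the {\it weight} $j$. By Taylor's formula, a smooth Lagrangian independent of $x$ is scaling invariant exactly when it is a polynomial in $\nabla u,\dots,\nabla^mu$, homogeneous of weight $n$. We allow all of these, together with terms of lower weight and a dependence on $x$.

\begin{defi}
A Lagrangian $L$ is admissible if it is a polynomial in $\nabla u,\dots,\nabla^mu$ of weight at most $n$, with coefficients smooth on $\overline{B_1}\times\R^k$, and if its part $\frac12A(x,u)(\nabla^mu,\nabla^mu)$ which is quadratic in $\nabla^mu$ satisfies the Legendre--Hadamard condition
$$A(x,y)(b\otimes\xi^m,b\otimes\xi^m)>0\qquad\hbox{for } y\in N,\quad 0\ne b\in T_yN,\quad 0\neq\xi\in\R^n .$$
A map $u\in W^{m,2}(B_1,N)$ is an $f$-approximate critical point if
\begin{equation}\label{crit}
\frac d{dt}\Big|_{t=0}E(\Pi(u+t\varphi))=\int f\cdot\varphi\qquad\hbox{for all }\varphi\in C_c^\infty(B_1,\R^k).
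\end{equation}
We write $L_a$ for the part of $L$ of weight $n$, frozen at $x=a$. A bubble at $a$ is a non-constant smooth critical point $\omega:\R^n\to N$ of $L_a$ which has a limit $\omega(\infty)$ at infinity and satisfies $\nabla^j\omega\in L^{n/j}$ for $1\le j\le m$.
\end{defi}

The class contains the extrinsic and intrinsic polyharmonic energies for any metric on the domain, the Paneitz and GJMS energies, and their anisotropic versions. One may add to each of them the pull-back of an $n$-form. Our main result is the following.

\begin{thm}\label{th1}
Let $L$ be admissible and let $u_i$ be $f_i$-approximate critical points with
\begin{equation}\label{bound}
\|\nabla^mu_i\|_{L^2(B_1)}+\|f_i\|_{L^2(B_1)}\le\Lambda .
\end{equation}
After passing to a subsequence, $f_i\rightharpoonup f_\infty$, and there are
\begin{enumerate}[i)]
\item an $f_\infty$-approximate critical point $u_\infty$,
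\item points $a_i^s\to a^s\in B_1$ and scales $\lambda_i^s\to0$, for $s=1,\dots,l$ with $l\geq0$,
\item bubbles $\omega^s$ at $a^s$,
\end{enumerate}
such that
$$u_i-u_\infty-\sum_{s=1}^l\left(\omega^s\Big(\frac{\cdot-a_i^s}{\lambda_i^s}\Big)-\omega^s(\infty)\right)\longrightarrow0\qquad\hbox{in } W^{m,2}_{loc}(B_1)\cap L^\infty_{loc}(B_1),$$
and, as measures on $B_1$,
$$L(u_i)\,dx\rightharpoonup L(u_\infty)\,dx+\sum_{s=1}^l\Big(\int_{\R^n}L_{a^s}(\omega^s)\Big)\delta_{a^s}.$$
\end{thm}

The theorem applies in particular, along a suitable sequence of times, to any solution of the gradient flow of $E$ which stays bounded in $W^{m,2}$ and has a square integrable time derivative. Since it concerns weak solutions, its proof requires an $\eps$-regularity theorem, which also gives the following.

\begin{thm}\label{th2}
Every critical point $u\in W^{m,2}(B_1,N)$ of an admissible Lagrangian is smooth.
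\end{thm}

For conformally invariant problems on surfaces, regularity is due to H\'elein \cite{He} and Rivi\`ere \cite{Ri}, and quantization to \cite{Jo,Pa,DT,LR2}. For biharmonic maps, see \cite{CWY,Wa,LmR} for regularity and \cite{HM,LR1,WZ,LY} for quantization and necks. For $m\ge3$, regularity of polyharmonic maps was proved by Gastel and Scheven \cite{GS}, and conservation laws were found in \cite{dLG,HL}. Ai and Yin \cite{AY} proved the energy identity and the no-neck property for extrinsic polyharmonic maps. In all these works the principal part is a power of a Laplacian. Regularity then rests on an antisymmetric potential, and the neck analysis on separation of variables. Neither is available for a general $A$, while systems with the same growth and no further structure have discontinuous solutions \cite{Fr}. Note that we take smooth data and $f_i\in L^2$, whereas \cite{LR1} treats $C^3$ targets and $f_i\in L^p$ with $p>1$.

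Our substitute for antisymmetry is a Riemannian metric on the target, obtained by averaging the inverse of the principal symbol over the sphere. Up to its Levi-Civita connection, the critical term of the equation has mean zero on fundamental solutions. We deduce that the averages of a solution of the adjoint equation are almost parallel along the averages of $u$ as the scale decreases, so that this solution is bounded. It plays the part of the matrix in the conservation laws of \cite{Ri,LmR}. The transport across scales is close in spirit to Tao's gauge for wave maps \cite{Ta}. The positivity of the same metric excludes necks.

Two restrictions remain in theorem \ref{th1}, as in \cite{HM,LR1}. The bound \eqref{bound} is not implied by a bound on the intrinsic energy, and the dimension is critical. For harmonic maps the restriction on the dimension was removed by Lin and Rivi\`ere \cite{LinR} for spheres, and by Naber and Valtorta \cite{NV} in general. For intrinsic biharmonic maps, neither restriction can be removed. By a {\it blow-up limit} we mean an almost everywhere limit of a subsequence of $u_i(a_i+r_i\,\cdot)$ with $r_i\to0$.

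\begin{thm}\label{th3}
Each of the following holds for some smooth Riemannian metric on a torus $N$.
\begin{enumerate}[i)]
\item For every $\kappa>0$ there are smooth intrinsic biharmonic maps $u_i:B_1\subset\R^4\to N$ with $|\nabla u_i|^2+|\nabla^2u_i|\le C|x|^{-2}$ such that
$$|\tau(u_i)|^2dx\rightharpoonup\kappa\,\delta_0,\qquad\hbox{while}\qquad \sup_{B_1}|x|^2|\tau(u_i)|\to0 .$$
In particular the weak limit and all blow-up limits are harmonic, and carry no intrinsic bi-energy.
\item There is $\kappa_0>0$ such that, for all $d\ge5$ and $\kappa\ge\kappa_0$, there are smooth intrinsic biharmonic maps $u_i:B_1\subset\R^d\to N$, bounded in $W^{2,2}$ and converging weakly to a constant, with
$$|\tau(u_i)|^2dx\rightharpoonup\kappa\,\mathcal H^{d-4}|_{\{0\}\times\R^{d-4}} .$$
Up to translations and dilations there is only one non-constant blow-up limit. It does not depend on $\kappa$, and it is not a function of four variables.
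\end{enumerate}
\end{thm}

Necks winding around a closed geodesic appear, for other equations, in \cite{Pa,LW}. Warped targets tailored to a prescribed behaviour were used by Topping \cite{To}. Our metrics are not analytic, and we do not know what happens for analytic targets.

\medskip
Section \ref{s1} puts the equation in normal form and section \ref{s2} collects two linear estimates. Section \ref{s3} contains the $\eps$-regularity theorem, and section \ref{s4} the estimate in annular regions. Theorems \ref{th1} and \ref{th3} are proved in sections \ref{s5} and \ref{s6}. Two technical lemmas are left to section \ref{s7}.

\section{The equation in normal form}\label{s1}

We write $D=\nabla^m$, $D^*$ for its formal adjoint, and $\partial_\alpha=\partial/\partial y^\alpha$. Repeated Greek indices are summed. Constants implicit in $\lesssim$ depend only on $L$, $N$ and $\Lambda$. We set
$$e(u)=\sum_{j=1}^m|\nabla^ju|^{n/j},\qquad[u]_S=\sum_{j=1}^m\|\nabla^ju\|_{L^{n/j}(S)} .$$
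By the Gagliardo--Nirenberg inequalities, \eqref{bound} gives $\int_{B_1}e(u_i)\le\Lambda'$ for a constant $\Lambda'$.

We first remove the constraint. Let $\theta$ be a cut-off function equal to $1$ near $N$ and supported in a thin tubular neighbourhood. Replace $L$ by
$$\theta(u)\Big(L(\Pi u)+\tfrac12|D(u-\Pi u)|^2\Big)+\tfrac12(1-\theta(u))|Du|^2 .$$
This is again a polynomial of weight at most $n$, and it agrees with $L$ on $N$-valued maps. Its first variation at such a map is the left side of \eqref{crit}, because $u+t\varphi-\Pi(u+t\varphi)=O(t)$. Its principal part at $y\in N$ is $A(PU,PU)+|U-PU|^2$, where $P$ projects onto $T_yN$. We extend the coefficients in $x$ by a similar cut-off.

We may therefore assume that the coefficients are defined for all $X=(x,y)\in\R^n\times\R^k$ and are bounded with all their derivatives. We may also assume that the symmetric matrix $a(X,\xi)$ defined by
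$$b\cdot a(X,\xi)b'=A(X)(b\otimes\xi^m,b'\otimes\xi^m)$$
satisfies $a\ge c|\xi|^n\,{\rm Id}$ with $c>0$.

A monomial of weight $n$ with only two factors belongs to the principal part. Hence \eqref{crit} reads
\begin{equation}\label{EL}
\int A(x,u)(Du,D\varphi)+\tfrac12\partial_\alpha A(x,u)(Du,Du)\varphi^\alpha+\sum_{j=0}^m(P_j+Q_j)\cdot\nabla^j\varphi=\int f\cdot\varphi .
\end{equation}
Here $P_j$ and $Q_j$ are sums of monomials $c(x,u)\nabla^{i_1}u\cdots\nabla^{i_s}u$ in derivatives of order between $1$ and $m$. Those of $Q_j$ have weight at most $n-j-1$. Those of $P_j$ have weight $n-j$ and at least two factors, and at least three if $j=0$. By mollification, \eqref{EL} holds for all compactly supported $\varphi\in W^{m,2}\cap L^\infty$.

The rescaled map $u(x_0+\rho x)$ solves the Euler--Lagrange equation of a rescaled Lagrangian $L^\rho$. This is \eqref{EL} with the coefficients evaluated at $(x_0+\rho x,u)$, with every monomial of $Q_j$ multiplied by a positive power of $\rho$, and with a right side satisfying $\|f\|_2\le\Lambda\rho^m$. For $0\le\rho\le1$ we call any $W^{m,2}_{loc}$ solution of such an equation a {\it $\rho$-solution}. The $0$-solutions are the critical points of $L^0=L_{x_0}$.

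Now define
$$M(X)=(2\pi)^{-n}\int_{S^{n-1}}a(X,\xi)^{-1}d\xi,\qquad g=M^{-1}.$$
For each $x$, $g(x,\cdot)$ is a Riemannian metric on $\R^k$, uniformly equivalent to the Euclidean one. Let $\Gamma^\gamma_{\alpha\beta}$ be its Christoffel symbols and $\Gamma_\alpha$ the matrix $(\Gamma^\gamma_{\alpha\beta})_{\gamma,\beta}$. With $(e_\gamma)$ the standard basis of $\R^k$, set
$$C_\alpha(U,U')=\Gamma^\gamma_{\alpha\beta}A(e_\gamma\otimes U^\beta,U'),\qquad 2R_\alpha(U,U')=\partial_\alpha A(U,U')-C_\alpha(U,U')-C_\alpha(U',U).$$

\begin{prop}\label{pn}
We have $\frac12\partial_\alpha A(U,U)=C_\alpha(U,U)+R_\alpha(U,U)$, and the symbol $\mathsf r_\alpha$ of $R_\alpha$ satisfies
$$\int_{S^{n-1}}a^{-1}\mathsf r_\alpha a^{-1}d\xi=0 .$$
\end{prop}

\pf{proposition \ref{pn}}
The first claim is the definition of $R_\alpha$. Since $2\mathsf r_\alpha=\partial_\alpha a-\Gamma_\alpha^Ta-a\Gamma_\alpha$, the integral is a multiple of $\partial_\alpha M+M\Gamma_\alpha^T+\Gamma_\alpha M$. This vanishes because $\partial_\alpha g=g\Gamma_\alpha+\Gamma_\alpha^Tg$.\fin

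Fix a radial function $\eta$ with $\hat\eta\in C_c^\infty$ equal to $1$ near $0$, and let $\hat\psi=-\xi\cdot\nabla\hat\eta$. For a function $h$ we use the averages at the origin
$$h_r=\int r^{-n}\eta(x/r)h(x)\,dx,\qquad \dot h_r:=-r\partial_rh_r=\int r^{-n}\psi(x/r)h(x)\,dx .$$
Define matrix valued functions $H(X,\cdot)$ and $Z_\alpha(X,\cdot)$ by $\hat H=\hat\psi\,a^{-1}$ and $\hat Z_\alpha=\hat\psi\,a^{-1}\mathsf r_\alpha a^{-1}$. They are bounded in the Schwartz class, uniformly in $X$. Both $a^{-1}$ and $a^{-1}\mathsf r_\alpha a^{-1}$ are homogeneous of degree $-n$, and $\int_0^\infty\hat\psi(r\xi)\frac{dr}r=1$. Hence
\begin{equation}\label{null}
H(X,0)=M(X),\qquad Z_\alpha(X,0)=0 .
\end{equation}
For $b\in\R^k$, $\zeta=H(X,\cdot/r)b$ and $\zeta_\alpha=Z_\alpha(X,\cdot/r)b$, the Fourier transform gives
\begin{equation}\label{frozen}
\int A(X)(Dh,D\zeta)=b\cdot\dot h_r,\qquad\int R_\alpha(X)(Dh,D\zeta)=\int A(X)(Dh,D\zeta_\alpha).
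\end{equation}

\section{Preliminaries}\label{s2}

Define $q<2<p$ by $\frac1q=\frac12+\frac1{2n}$ and $\frac1p+\frac1q=1$. Then $W^{m,p}$ embeds in $C^{1/2}$. Let $\cW$ be the space of $\varphi\in L^{2n}(\R^n,\R^k)$ with $D\varphi\in L^q\cap L^2$. The Sobolev inequalities, in Lebesgue and Lorentz spaces, give for $\varphi\in\cW$
\begin{equation}\label{sob}
\|\nabla^j\varphi\|_{n/(j+1/2)}\lesssim\|D\varphi\|_q\quad(0\le j\le m),\qquad\|\nabla^j\varphi\|_{n/j,2}\lesssim\|D\varphi\|_2\quad(1\le j\le m).
\end{equation}
We also use H\"older's inequality in Lorentz spaces, and the fact that $|x|^{-j}\in L^{n/j,\infty}$. The first lemma is a standard estimate for coefficients with small mean oscillation, compare \cite{DK}.

\begin{lemma}\label{lin}
Let $v:\R^n\to\R^n\times\R^k$ with $\|\nabla v\|_n$ small enough. For every $F\in L^q\cap L^2$ there is a unique $\varphi\in\cW$ with $D^*(A(v)D\varphi-F)=0$. It satisfies $\|D\varphi\|_s\lesssim\|F\|_s$ for $s=q$ and $s=2$.
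\end{lemma}

\pf{lemma \ref{lin}}
Let $\varphi$ be a solution and $1<s_0<s_1<s$. For a ball $B$, let $A_B$ be the mean of $A(v)$ on $B$. Then
$$D\varphi=T_B\big(F+(A_B-A(v))D\varphi\big),\qquad T_B=D(D^*A_BD)^{-1}D^*,$$
and the $T_B$ are Calder\'on--Zygmund operators with uniform bounds. So the mean oscillation of $T_BG$ on $B$ is at most $C\sum_{i\ge1}2^{-i}(\fint_{2^iB}|G|^{s_0})^{1/s_0}$. By the Poincar\'e and John--Nirenberg inequalities, the $L^t$ mean of $A(v)-A_B$ on $2^iB$ is at most $C_t\,i\,\|\nabla v\|_n$. With $\mathcal M$ the maximal function, we get
$$(D\varphi)^\sharp\lesssim(\mathcal M|F|^{s_0})^{1/s_0}+\|\nabla v\|_n(\mathcal M|D\varphi|^{s_1})^{1/s_1}.$$
The Fefferman--Stein inequality now gives the estimate. It holds uniformly for $tA+(1-t){\rm Id}$, $0\le t\le1$, so existence follows by the method of continuity.\fin

\begin{lemma}\label{hardy}
Let $\mu_r(x)=r^{-m}(1+|x|/r)^{-2n}$. Then
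$$\int_0^\infty\!\!\int_{\R^n}|h-h_r|\,|F|\,\mu_r\,dx\,\frac{dr}r\lesssim\|\nabla h\|_{n,2}\|F\|_2 .$$
\end{lemma}

\pf{lemma \ref{hardy}}
If $1\le s<n/j$, rearrangement and Hardy's inequality bound the norm of $r^j(\fint_{B_r}|G|^s)^{1/s}$ in $L^2(\frac{dr}r)$ by $C\|G\|_{n/j,2}$. Let $I(r)$ be the $L^3$ mean oscillation of $h$ on $B_r$, and let $J(r)=r^m(\fint_{B_r}|F|^{3/2})^{2/3}$. Using the Poincar\'e--Sobolev inequality with $s=\frac{3n}{n+3}$, we find that $I$ and $J$ are bounded in $L^2(\frac{dr}r)$ by $C\|\nabla h\|_{n,2}$ and $C\|F\|_2$ respectively. Telescoping the means of $h$ on dyadic balls gives
$$\int|h-h_r||F|\mu_r\lesssim\sum_{i,l\ge0}2^{-i}\min(1,2^{i-l})\,I(2^lr)J(2^ir).$$
The coefficients are summable, and we conclude by the Cauchy--Schwarz inequality.\fin

\section{$\eps$-regularity}\label{s3}

\begin{thm}\label{ereg}
There is $\eps_0\in(0,\frac12)$ with the following property. If $u$ is a $\rho$-solution in $B_1$ with mean value $c$, and $\eps:=[u]_{B_1}+\rho\le\eps_0$, then $\|u-c\|_{W^{m,p}(B_{1/2})}\lesssim\eps$.
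\end{thm}

\pf{theorem \ref{ereg}}
We argue by duality.

\step{Step 1: Localization}
Take $\chi_1,\chi_2,\chi_3\in C_c^\infty(B_1)$ with $\chi_1=1$ on $B_{1/2}$ and $\chi_{i+1}=1$ near the support of $\chi_i$. Set
$$w=\chi_1(u-c),\quad z=\chi_2(u-c),\quad\tilde u=c+\chi_3(u-c),\quad\tilde x=x_0+\rho\chi_3x,\quad v=(\tilde x,\tilde u).$$
By \eqref{sob}, $\|\nabla^jv\|_{n/j,2}+\|\nabla^jz\|_{n/j,2}\lesssim\eps$ for $1\le j\le m$. Testing the equation with $\chi_2\zeta$ gives, for every Schwartz function $\zeta$,
\begin{equation}\label{L1}
\int A(v)(Dz,D\zeta)=\sum_{j=0}^m\int h_j\cdot\nabla^j\zeta,\qquad\|h_0\|_1+\sum_{j=1}^m\|h_j\|_{\frac n{n-j},1}\lesssim\eps .
\end{equation}
Indeed, the terms of weight $n$ are in $L^1$. For $j\ge1$, the monomials of $P_j$ have at least two factors with second Lorentz exponent $2$. The remaining terms come from $Q_j$, from $f$ and from the derivatives of $\chi_2$. They are supported in $B_1$ and have a better Lebesgue exponent than required.

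In each monomial of $P_j$, single out one factor $\nabla^lu$ and evaluate the rest on $v$. This gives coefficients $V_{jl}$, for $0\le j\le m$, $1\le l\le m$ and $j+l<n$, such that $P_j\cdot\nabla^j\varphi=\sum_lV_{jl}(\nabla^j\varphi,\nabla^lu)$ on the support of $\chi_1$. They satisfy
\begin{equation}\label{V}
\|V_{jl}\|_{\frac n{n-j-l},2}\lesssim\eps\quad(j\ge1),\qquad\|V_{0l}\|_{\frac n{n-l},1}\lesssim\eps ,
\end{equation}
the last bound because $V_{0l}$ still has two factors. Define
$$\cB(\zeta,\varphi)=\int A(v)(D\zeta,D\varphi)+\big(C_\alpha(v)(D\tilde u,D\zeta)+R_\alpha(v)(Dz,D\zeta)\big)\varphi^\alpha+\sum_{j,l}V_{jl}(\nabla^j\varphi,\nabla^l\zeta).$$
Let $G\in C_c^\infty$ be non-zero. In the next two steps we find $\varphi\in\cW\cap L^\infty$ such that
\begin{equation}\label{adj}
\cB(\zeta,\varphi)=\int G\cdot D\zeta\quad\hbox{for all }\zeta\in W^{m,2}(\R^n),\qquad\|D\varphi\|_q\lesssim\|G\|_q .
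\end{equation}

\step{Step 2: A truncated adjoint equation}
Let $K=C_0\|G\|_{2,1}$, with $C_0$ large, and let $T$ be the nearest point retraction of $\R^k$ onto $\overline{B_K}$. In $\cB$, replace $\varphi$ by $T\varphi$ wherever it is not differentiated. The terms after the first then take the form $\sum_l\int F_l[\varphi]\cdot\nabla^l\zeta$. If $\|D\varphi\|_2\le K$, then \eqref{sob} and \eqref{V} give
$$\|F_l[\varphi]\|_{\frac n{n-l}}\lesssim\eps K,\qquad\|F_l[\varphi]-F_l[\varphi']\|_{\frac n{n-l+1/2}}\lesssim\eps\|D(\varphi-\varphi')\|_q .$$
We can write $\int F\cdot\nabla^l\zeta=\int S_lF\cdot D\zeta$, with $S_l$ a Fourier multiplier homogeneous of degree $l-m$. It maps the two spaces above into $L^2$ and $L^q$ respectively.

Consider the map sending $\varphi$ to the solution given by lemma \ref{lin} for $F=G-\sum_lS_lF_l[\varphi]$. For $C_0$ large and $\eps_0$ small, it preserves $\{\varphi\in\cW:\|D\varphi\|_2\le K\}$ and is a contraction for the complete metric $\|D(\varphi-\varphi')\|_q$. Its fixed point solves the truncated form of \eqref{adj}, with $\|D\varphi\|_2\le K$ and $\|D\varphi\|_q\lesssim\|G\|_q$.

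\step{Step 3: The truncation is inactive}
Fix any point of $\R^n$ and take it as the origin. Since $\varphi\in L^{2n}$, we have $\varphi_r\to0$ as $r\to\infty$. Let $(r_0,\infty)$ be the largest interval of this form on which $|\varphi_r|<K$. On it we have $|T\varphi-\varphi_r|\le|\varphi-\varphi_r|$.

For $r>r_0$ and a basis vector $b$, test the truncated equation with $\zeta=H(v_r,\cdot/r)b$, and put $\zeta_\alpha=Z_\alpha(v_r,\cdot/r)b$. Note that $|D\zeta|+|D\zeta_\alpha|\lesssim\mu_r$. In the terms containing $A$, $C_\alpha$ and $R_\alpha$, we replace $v$ by $v_r$ in the coefficients and $T\varphi$ by $\varphi_r$. By \eqref{frozen}, the three terms become
$$b\cdot\dot\varphi_r+b_\gamma\Gamma^\gamma_{\alpha\beta}(v_r)\varphi_r^\alpha\dot{\tilde u}^\beta_r+\varphi_r^\alpha\int A(v_r)(Dz,D\zeta_\alpha).$$
In the last integral we change $A(v_r)$ back to $A(v)$ and use \eqref{L1}. Summing over $b$, we obtain
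\begin{equation}\label{ode}
\big|\dot\varphi_r+\dot{\tilde u}^\beta_r\,\Gamma_\beta(v_r)\varphi_r\big|\lesssim\mathcal E_1(r)+\mathcal E_2(r)+\mathcal E_3(r).
\end{equation}
Here we used $\Gamma^\gamma_{\alpha\beta}=\Gamma^\gamma_{\beta\alpha}$, and the errors are
\begin{align*}
\mathcal E_1&=\int\Big(|v-v_r|\big(|D\varphi|+K|Dv|+K|Dz|\big)+|\varphi-\varphi_r|\big(|Dv|+|Dz|\big)\Big)\mu_r,\\
\mathcal E_2&=\sum_b\int|G||D\zeta|+\sum_l\Big(K|V_{0l}|+\sum_{j\ge1}|V_{jl}||\nabla^j\varphi|\Big)|\nabla^l\zeta|,\\
\mathcal E_3&=K\sum_{b,\alpha,j}\int|h_j||\nabla^j\zeta_\alpha| .
\end{align*}
Lemma \ref{hardy} gives $\int\mathcal E_1\frac{dr}r\lesssim\eps K$. For $j\ge1$ we have
$$\int_0^\infty\big(|\nabla^j\zeta(x)|+|\nabla^j\zeta_\alpha(x)|\big)\frac{dr}r\lesssim|x|^{-j}.$$
With \eqref{sob} and \eqref{V}, this gives $\int\mathcal E_2\frac{dr}r\lesssim\|G\|_{2,1}+\eps K$. Finally, by \eqref{null}, $|\zeta_\alpha(x)|\lesssim\min(|x|/r,r/|x|)$. So $\int_0^\infty|\zeta_\alpha(x)|\frac{dr}r\lesssim1$, and \eqref{L1} gives $\int\mathcal E_3\frac{dr}r\lesssim\eps K$. This is where proposition \ref{pn} is used.

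Put $\Phi(r)=g(v_r)(\varphi_r,\varphi_r)$. As the connection is metric, \eqref{ode} implies
$$|r\Phi'(r)|\lesssim K(\mathcal E_1+\mathcal E_2+\mathcal E_3)+K^2|\dot{\tilde x}_r| .$$
Moreover $|\dot{\tilde x}_r|\lesssim\rho\min(r,r^{-n})$. Integrating from infinity, we find $|\varphi_r|^2\lesssim(\eps+C_0^{-1})K^2$ for $r>r_0$. For $C_0$ large and $\eps_0$ small this gives $|\varphi_r|\le K/2$, and therefore $r_0=0$. Letting $r\to0$ at Lebesgue points, we get $|\varphi|\le K$ almost everywhere. This proves \eqref{adj}.

\step{Step 4: Conclusion}
The function $\chi_1\varphi$ is admissible in \eqref{EL}. By proposition \ref{pn},
$$\cB(u-c,\chi_1\varphi)=\int f\cdot\chi_1\varphi-\sum_j\int Q_j\cdot\nabla^j(\chi_1\varphi).$$
By \eqref{sob}, the right side is at most $C\rho\|D\varphi\|_q$ in absolute value.

In $\cB$, the coefficient of $\nabla^j\varphi\,\nabla^l\zeta$ is bounded in $L^{n/(n-j-l)}$. The difference $\cB(w,\varphi)-\cB(u-c,\chi_1\varphi)$ is a sum of integrals over $B_1$ in which such a coefficient multiplies derivatives of $\chi_1$ and $\nabla^{j'}\varphi\,\nabla^{l'}(u-c)$, with $j'+l'<j+l$. Since
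$$(n-j-l)+(j'+\tfrac12)+l'<n,$$
H\"older's inequality bounds each of them by $C\eps\|D\varphi\|_q$. For $l'=0$ we use here that $\|u-c\|_{L^t(B_1)}\le C_t\eps$ for all $t<\infty$.

Taking $\zeta=w$ in \eqref{adj}, we conclude that $|\int G\cdot Dw|\lesssim\eps\|G\|_q$ for all $G$. Hence $\|Dw\|_p\lesssim\eps$.\fin

Theorem \ref{th2} is contained in the next lemma.

\begin{lemma}\label{boot}
A $\rho$-solution lies in $W^{m+1,2}_{loc}$ and in $W^{m,s}_{loc}$ for all $s<\infty$. It is smooth if $f$ is smooth.
\end{lemma}

\pf{lemma \ref{boot}}
Applied on small balls, theorem \ref{ereg} shows that $u$ is continuous and that $Du\in L_{loc}^{n/(m-\sigma)}$ with $\sigma=\frac12$. Suppose that this holds for some $\sigma\in[\frac12,m)$. Then $\nabla^iu$ is locally in $L^{n/(i-\sigma)}$ if $i>\sigma$, and in every $L^s$ otherwise.

Apart from the principal term, every monomial multiplying $\nabla^j\varphi$ in \eqref{EL} has at least two factors or has weight at most $n-j-1$. It therefore lies in $L_{loc}^{n/(n-j-\sigma')}$ for $0<\sigma'<\min(\sigma+\frac12,m)$. Also $L^2\subset W^{-m,s}_{loc}$ for all $s<\infty$. The interior $L^s$ theory for continuous coefficients now improves $\sigma$ to $\sigma'$. After finitely many steps we reach any given finite exponent.

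The functions $A(x,u)$ and $P_m+Q_m$ do not involve $Du$, so they lie in $W^{1,s}_{loc}$ for all $s<\infty$. Difference quotients then give $u\in W^{m+1,2}_{loc}$. If $f$ is smooth, they give $u\in W^{m+l,s}_{loc}$ for all $l$ and $s$, by induction on $l$.\fin

We shall use twice the following consequence of G\aa rding's inequality. Suppose that $w_i$ is bounded in $W^{m,p}_{loc}$ and that continuous, uniformly elliptic coefficients $A_i$ converge locally uniformly. If $D^*(A_iDw_i)$ is precompact in $W^{-m,2}_{loc}$, then $w_i$ is precompact in $W^{m,2}_{loc}$.

Let $\eps_2>0$ be such that $\int_Se(u)\le\eps_2$ implies $[u]_S\le\eps_0/2$.

\begin{lemma}\label{comp}
Let $u_i$ be $N$-valued $\rho_i$-solutions in open sets exhausting $U$, with $\int e(u_i)\le\Lambda'$ and $\rho_i\to\rho$. For a subsequence, there are a $\rho$-solution $u$ in $U$ and a finite set $\Sigma\subset U$ such that $u_i\to u$ in $W^{m,2}_{loc}\cap C^0_{loc}(U\setminus\Sigma)$, and
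$$e(u_i)\,dx\rightharpoonup e(u)\,dx+\sum_{a\in\Sigma}\mathfrak m_a\delta_a,\qquad\mathfrak m_a\ge\eps_2 .$$
\end{lemma}

\pf{lemma \ref{comp}}
Let $\Sigma$ be the set of atoms of mass at least $\eps_2$ of a limit of $e(u_i)dx$. By theorem \ref{ereg}, $u_i$ is bounded in $W^{m,p}_{loc}(U\setminus\Sigma)$. There the non-principal terms of the equation are precompact in $W^{-m,2}_{loc}$, by the Sobolev and Rellich theorems. Hence a subsequence converges strongly, and the limit solves the equation in $U\setminus\Sigma$.

Points have zero $W^{m,2}$ capacity in $\R^{2m}$. So there are uniformly bounded cut-off functions, equal to $1$ near $\Sigma$, which tend to $0$ in $W^{m,2}$ and almost everywhere. Using them in \eqref{EL} shows that the equation holds in $U$.\fin

\section{Uniform estimate in annular regions}\label{s4}

The following estimate takes the place of the three circle arguments of \cite{LY,AY}.

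\begin{thm}\label{neck}
There are $\eps_1\in(0,\eps_2)$ and $C$ with the following property. Let $u$ be an $N$-valued $\rho$-solution in $B_1$, and suppose that for some $0<\lambda<\frac12$
$$\int_{B_1}e(u)\le\Lambda',\qquad\int_{B_1\setminus B_\lambda}e(u)\le\eps_1 .$$
Then $[u]_{B_{2r}\setminus B_r}\le C\big(\sqrt{\lambda/r}+\sqrt r\big)$ for $\lambda\le r\le\frac12$.
\end{thm}

\pf{theorem \ref{neck}}
Otherwise there are counterexamples $u_i$, $\lambda_i$ with $\eps_1=1/i$ and $C=i$. Choose $r_i$ maximizing the quotient of $[u_i]_{B_{2r}\setminus B_r}$ by $\sqrt{\lambda_i/r}+\sqrt r$, and let $\nu_i=[u_i]_{B_{2r_i}\setminus B_{r_i}}$. Then $\nu_i\to0$ and $\nu_i>i(\sqrt{\lambda_i/r_i}+\sqrt{r_i})$. Therefore
\begin{equation}\label{scales}
r_i\to0,\qquad\lambda_i/r_i\to0,\qquad r_i/\nu_i^2\to0 .
\end{equation}
The map $U_i=u_i(r_i\,\cdot)$ is a $\rho_ir_i$-solution. Let $c_i$ be its mean on $B_2\setminus B_1$, and set $w_i=(U_i-c_i)/\nu_i$. By the choice of $r_i$, we have $[w_i]_{B_2\setminus B_1}=1$ and, for each $s>0$ and $i$ large,
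\begin{equation}\label{growth}
[w_i]_{B_{2s}\setminus B_s}\le\max(s^{1/2},s^{-1/2}).
\end{equation}

By theorem \ref{ereg} and \eqref{scales}, $w_i$ is bounded in $W^{m,p}_{loc}(\R^n\setminus\{0\})$. Along a subsequence, the principal coefficients therefore converge locally uniformly to a constant $A_0=A(X_0)$. After division by $\nu_i$, the other terms of the equation are $O(\nu_i+r_i/\nu_i)$ in $W^{-m,2}_{loc}(\R^n\setminus\{0\})$. Hence a subsequence of $w_i$ converges strongly in $W^{m,2}_{loc}(\R^n\setminus\{0\})$ to a solution $w$ of $D^*A_0Dw=0$. It satisfies \eqref{growth} and $[w]_{B_2\setminus B_1}=1$.

Apply the Poho\v{z}aev inequality of lemma \ref{poh} to $U_i$ and divide by $\nu_i^2$. By \eqref{scales}, we obtain $\cP_{A_0}(w)=0$. Lemma \ref{liou} then shows that $w$ is constant, which is a contradiction.\fin

Summing over dyadic annuli, and using theorem \ref{ereg} for the oscillation, we get under the same hypotheses
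\begin{equation}\label{sum}
[u]_{B_r\setminus B_{R\lambda}}+\osc_{B_r\setminus B_{R\lambda}}u\lesssim R^{-1/2}+r^{1/2}\qquad\hbox{if } R\ge4\hbox{ and }R\lambda<r\le\eps_0/2 .
\end{equation}

\section{Proof of theorem \ref{th1}}\label{s5}

Put $\eps_3=\eps_1/2$ and $\|h\|_S=\sup_S|h|+[h]_S$. We pass to subsequences freely. In view of lemma \ref{comp}, it suffices to prove the following statement for every integer $l\geq1$.

\medskip\noindent
$(*)_l$ {\it In the situation of lemma \ref{comp}, let $a\in\Sigma$ with $\mathfrak m_a\le l\eps_3$. Then there are finitely many bubbles concentrating at $a$ such that the remainder in theorem \ref{th1} tends to $0$ in $\|\cdot\|_{B_\delta(a)}$ for some $\delta>0$. Moreover the limit of $L^{\rho_i}(u_i)dx$ has at $a$ an atom equal to the sum of their energies.}

\medskip
Since $\mathfrak m_a\ge\eps_2>2\eps_3$, the statement $(*)_1$ is empty. We assume $(*)_{l-1}$ and prove $(*)_l$.

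\step{Step 1: Choice of the scale}
Choose $\delta<1$ such that $\overline{B_{2\delta}(a)}\subset U$ meets $\Sigma$ only at $a$, and $\int_{B_{2\delta}(a)}e(u)<\eps_3/2$. Let $B_{\lambda_i}(a_i)\subset B_{2\delta}(a)$ be a ball of least radius on which $e(u_i)$ has integral $\mathfrak m_a-\eps_3$. Then $\lambda_i>0$, $\lambda_i\to0$ and $a_i\to a$. For $i$ large,
\begin{equation}\label{small}
\int_{B_\delta(a_i)\setminus B_{\lambda_i}(a_i)}e(u_i)\le2\eps_3=\eps_1 .
\end{equation}

\step{Step 2: Blow-up}
The maps $\tilde u_i=u_i(a_i+\lambda_i\,\cdot)$ are $\rho_i\lambda_i$-solutions. By lemma \ref{comp}, they converge to a $0$-solution $\omega$ on $\R^n$, away from a finite set $\Sigma'$. By \eqref{small}, $\Sigma'\subset\overline{B_1}$. The map $\omega$ is smooth by lemma \ref{boot}, and $\int e(\omega)\le\Lambda'$.

By the minimality of $\lambda_i$, every point of $\Sigma'$ has mass at most $\mathfrak m_a-\eps_3\le(l-1)\eps_3$. So $(*)_{l-1}$ applies at each of them. It gives bubbles of $\tilde u_i$, which become bubbles of $u_i$ on composing the rescalings. We add $\omega$ to this list if it is not constant, and we call $\mathcal R_i$ the resulting remainder.

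\step{Step 3: Analysis of the neck region}
Let $\mathcal N_i=B_r(a_i)\setminus B_{R\lambda_i}(a_i)$, with $r$ small and $R$ large. By \eqref{small} and \eqref{sum},
\begin{equation}\label{nn}
[u_i]_{\mathcal N_i}+\osc_{\mathcal N_i}u_i\lesssim R^{-1/2}+(r/\delta)^{1/2}.
\end{equation}
The maps $u_i$ converge uniformly to $u$ near the outer boundary of $\mathcal N_i$ and, after rescaling, to $\omega$ near the inner one. As $u$ is continuous, it follows that $\omega$ has a limit at infinity and that $\omega(\infty)=u(a)$.

On $B_\delta(a)\setminus B_r(a_i)$ the remainder tends to $0$, because $u_i\to u$ there and the bubble terms tend to $0$. On $B_{R\lambda_i}(a_i)$ it is, after rescaling, the remainder of $\tilde u_i$ minus the function $u-u(a)$. Both tend to $0$. On the neck, the bubbles coming from $\Sigma'$ are negligible, and \eqref{nn} gives
$$\limsup_{i\to\infty}\|\mathcal R_i\|_{\mathcal N_i}\lesssim R^{-1/2}+(r/\delta)^{1/2}+\|u-u(a)\|_{B_{2r}(a)}+\|\omega-\omega(\infty)\|_{\R^n\setminus B_R}.$$
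Letting $R\to\infty$ and $r\to0$, we get $\|\mathcal R_i\|_{B_\delta(a)}\to0$.

Finally, $|L^{\rho_i}(u_i)|\lesssim1+e(u_i)$, so by \eqref{nn} the neck carries no energy in the same limit. By $(*)_{l-1}$, the energy in $B_{R\lambda_i}(a_i)$ converges to that of $\omega$ in $B_R$ plus the energies of the other bubbles. This proves $(*)_l$ and the theorem.\fin

\section{Proof of theorem \ref{th3}}\label{s6}

We choose the maps first, and then a metric for which they are biharmonic.

\step{Step 1: Reduction to curves}
Let $Y$ be a flat manifold with coordinates $y$, and let $W,V$ be positive functions on $Y$. Give $Y\times S^3\times S^1$ the metric
$$|dy|^2+\tfrac23W(y)\,g_{S^3}+2V(y)\,g_{S^1}.$$
For $x\in\R^4$, $r=|x|$ and $s\in\R$, consider $u(x,s)=(v(r),x/r,e^{is})$. Its tension field is tangent to $Y$ and equals
\begin{equation}\label{ten}
\tau=\Delta v-r^{-2}\nabla W(v)-\nabla V(v),\qquad\Delta=\partial_r^2+3r^{-1}\partial_r .
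\end{equation}
The Euler--Lagrange operator of the bi-energy is equivariant under $O(4)\times O(2)$. Along $u$ it is therefore tangent to $Y$ and depends only on $r$. So $u$ is biharmonic exactly when $v$ is critical for $\int|\tau|^2r^3dr$, that is, when
\begin{equation}\label{jac}
\Delta\tau=\big(r^{-2}\nabla^2W(v)+\nabla^2V(v)\big)\tau .
\end{equation}
The same holds without the circle factor and without $V$. The Euclidean metrics of $\R^4$ and $\R^2$, with radial coordinates $y_1$ and $y_2$, correspond to $W_0=\frac32y_1^2$ and $V_0=\frac12y_2^2$.

In each case we shall build metrics $g_\alpha$ on a torus $\mathbb T$, and biharmonic maps $u_\alpha$ into $(\mathbb T,g_\alpha)$, depending smoothly on a small parameter $\alpha$. To obtain a single target, take a small smooth function $\alpha(\vartheta)$ on a circle which is equal to a constant $\alpha_i>0$ near each point of a convergent sequence $\vartheta_i$, with $\alpha_i\to0$. Let
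$$N=\big(\mathbb T\times S^1,\ g_{\alpha(\vartheta)}+d\vartheta^2\big),$$
isometrically embedded in some $\R^k$. The metric is a product near each slice $\{\vartheta=\vartheta_i\}$. Hence, for any $\lambda_i>0$, the maps
\begin{equation}\label{seq}
u_i=\big(u_{\alpha_i}(\cdot/\lambda_i),\vartheta_i\big)
\end{equation}
are biharmonic into $N$.

\step{Step 2: Dimension four}
Here there is no circle factor. Put $t=\log r$ and $\sigma=r^2\tau$, and let dots denote derivatives in $t$. Then \eqref{ten} and \eqref{jac} become
\begin{equation}\label{cyl}
\sigma=\ddot v+2\dot v-\nabla W(v),\qquad\ddot\sigma-2\dot\sigma=\nabla^2W(v)\sigma .
\end{equation}
Choose smooth functions $h,\xi,\beta$ with $\dot h>0$ and $\dot\xi>0$, such that
$$(h,\xi,\beta)=(e^t,e^{2t},0)\ \hbox{ for }t\le0,\qquad(h,\xi,\beta)=(3-e^{-2t},t+1,t+1)\ \hbox{ for }t\ge1 .$$
Define $W_*$ on $(0,3)$ by $W_*(h(t))=\frac12\dot h^2+2\int_{-\infty}^t\dot h^2$. It is positive and satisfies $W_*'(h)=\ddot h+2\dot h$. It equals $W_0$ for $y_1\le1$ and is constant for $y_1\ge h(1)$. We extend it as a smooth positive function, equal to $W_0$ for $y_1\ge5$.

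Set $G_2=\ddot\xi-2\dot\xi$, $G_3=\ddot\beta+2\dot\beta$ and $c(t)=\int_0^t(G_2\dot\xi+G_3\dot\beta)$. Evaluating all functions of $t$ at $t=h^{-1}(y_1)$, let
$$F_\alpha(y_1,y_2,y_3)=\alpha G_2\,(y_2-\alpha\xi)+\alpha G_3\,(y_3-\alpha\beta)+\frac{\dot G_2}{2\dot\xi}(y_2-\alpha\xi)^2+\alpha^2c .$$
This vanishes for $y_1\le1$. For $y_1\ge h(1)$ it equals $2\alpha(y_3-y_2)+\alpha^2c(1)$, and we use this formula for $y_1\geq 3$ as well. Along the curve $v=(h,\alpha\xi,\alpha\beta)$ we compute
$$\nabla F_\alpha=(0,\alpha G_2,\alpha G_3),\qquad\nabla\partial_2F_\alpha=(0,\dot G_2/\dot\xi,0).$$
So, for $W=W_*+F_\alpha$, the first equation of \eqref{cyl} gives $\sigma=(0,4\alpha\dot\xi,0)$. The second holds, since both of its sides equal $(0,4\alpha\dot G_2,0)$.

Now let $\mathbb T=(\R^4\times\R^2)/20\Z^6$. Here $y_1$ is the radial coordinate of the first factor and $(y_2,y_3)$ are the coordinates of the second. The function $F_\alpha$ is well defined, modulo the lattice, near the compact set
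$$\mathcal K=\{y_1\le3,\ y_2=y_3=0\}\cup\{h(2)\le y_1\le3,\ y_2=y_3\}.$$
Multiply $F_\alpha$ by a fixed cut-off function, equal to $1$ near $\mathcal K$ and supported in a thin neighbourhood of it. For small $\alpha$, the function $W$ is then positive and the curve stays where the cut-off is $1$. We obtain a smooth metric $g_\alpha$ on $\mathbb T$ and a biharmonic map $u_\alpha$ on $\R^4$. This map is smooth at the origin, since it equals $(x,\alpha|x|^2,0)$ on $B_1$. It satisfies $|\nabla^ju_\alpha|\le C_j(1+r)^{-j}$ for $j\geq1$.

In \eqref{seq}, choose $\lambda_i$ so that $32\pi^2\alpha_i^2\log(1/\lambda_i)=\kappa$. Then $|x|^2|\tau(u_i)|\le C\alpha_i\to0$. On the other hand, for every $\delta>0$,
$$\int_{B_\delta}|\tau(u_i)|^2=2\pi^2\int_{-\infty}^{\log(\delta/\lambda_i)}16\alpha_i^2\dot\xi^2\,dt\longrightarrow\kappa .$$
Any rescaling of $u_i$ converges smoothly, along a subsequence, away from at most one point, and its tension tends to $0$ there. This proves i).

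\step{Step 3: Dimension five and higher}
Now $y=(y_1,y_2,y_3,y_4)$, and primes denote derivatives in $r$. Let $I$ and $K$ be positive radial solutions of $\Delta\phi=\phi$ in dimension $4$, with $I$ smooth at $0$ and $K$ decreasing exponentially. For $W_0$ and $V_0$, equations \eqref{ten} and \eqref{jac} are solved by
\begin{align*}
v&=(r,\ I,\ r^2,\ 0),&\tau&=(0,0,8,0)&&\hbox{for }r\le1,\\
v&=(r^{-1},\ K,\ 3-r^{-2},\ \alpha\log r),&\tau&=(-4r^{-3},0,0,2\alpha r^{-2})&&\hbox{for }r\ge2 .
\end{align*}
In both ranges $\tau$ and $v'$ are linearly independent. Join the two pieces by a smooth curve with $v_1,v_2>0$ and $v_3'>0$, such that $v_1,v_2,v_3$ do not depend on $\alpha$ and $v_4$ is linear in $\alpha$. Let $\tau^0$ be its tension \eqref{ten} for $W_0$ and $V_0$. We now correct $W_0$ and $V_0$ near the arc $1\le r\le2$.

Take $\chi\in C_c^\infty((1,2))$, positive wherever $\tau^0$ and $v'$ are dependent for $\alpha=0$. Let $\nu$ be $\chi$ times the component of $e_4$ orthogonal to $v'$, and put $\tau=\tau^0+\nu$. For $\alpha=0$, both $\tau^0$ and $v'$ are orthogonal to $e_4$, so $\tau$ and $v'$ are independent for all $r$. This persists for small $\alpha$.

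If \eqref{ten} holds for some $W$ and $V$, then differentiating it and using the symmetry of Hessians gives
\begin{equation}\label{tang}
v'\cdot\big(r^{-2}\nabla^2W+\nabla^2V\big)\tau=\tau\cdot(\Delta v-\tau)'+2r^{-3}\tau\cdot\nabla W .
\end{equation}
Let $\tau^\perp\neq0$ be the component of $\tau$ orthogonal to $v'$. Define $\nu_1$ as the multiple of $\tau^\perp$ for which
\begin{equation}\label{nu}
2r^{-3}\tau\cdot(\nabla W_0+\nu_1)=v'\cdot\Delta\tau-\tau\cdot(\Delta v-\tau)',
\end{equation}
and put $\nu_2=-\nu-r^{-2}\nu_1$. By \eqref{tang} applied to $W_0$ and $V_0$, both vanish outside $[1,2]$.

Since $v_3'>0$, we can regard $r$ as a function of $y_3$. Set $\mathbf n=y-v(r)$, and
$$W=W_0+\nu_1\cdot\mathbf n,\qquad V_1=V_0+\nu_2\cdot\mathbf n .$$
The vectors $\nu_1,\nu_2$ are orthogonal to $v'$. So along the curve the two corrections vanish and have gradients $\nu_1$ and $\nu_2$. Hence \eqref{ten} holds for $W$ and $V_1$, with our $\tau$. The residual
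$$Z=\Delta\tau-(r^{-2}\nabla^2W+\nabla^2V_1)\tau$$
vanishes outside $[1,2]$, and it is orthogonal to $v'$ by \eqref{tang} and \eqref{nu}. With $\ell=\tau^\perp/|\tau^\perp|^2$, put
$$V=V_1+(Z\cdot\mathbf n)(\ell\cdot\mathbf n)-\tfrac12(Z\cdot\tau)(\ell\cdot\mathbf n)^2 .$$
Along the curve, the added term has zero gradient and its Hessian sends $\tau$ to $Z$. So both \eqref{ten} and \eqref{jac} hold for $W$ and $V$.

We cut off the corrections at a small fixed value of $|\mathbf n|$. Then $W$ and $V$ remain positive, and they differ from $W_0$ and $V_0$ only on a compact subset of $\{y_1,y_2>0\}$. Dividing $\R^4\times\R^2\times\R^2$ by a large cubic lattice gives $(\mathbb T,g_\alpha)$. The map
$$u_\alpha(x,s)=\big(v_1(r)\,x/r,\ v_2(r)e^{is},\ v_3(r),\ v_4(r)\big)$$
is smooth and biharmonic on $\R^5$. We extend it to $\R^d$ independently of the other variables. For $j\geq1$ it satisfies
\begin{equation}\label{dec}
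|\nabla^ju_\alpha|\le C_j\big(|\alpha|(1+r)^{-j}+(1+r)^{-j-1}\big).
\end{equation}

Let $\kappa_0=2\pi^2\int_0^\infty|\tau|^2r^3dr$, computed for $\alpha=0$. In \eqref{seq}, choose $\lambda_i\to0$ with $8\pi^2\alpha_i^2\log(1/\lambda_i)\to\kappa-\kappa_0$. By \eqref{dec}, the maps $u_i$ are bounded in $W^{2,2}(B_1)$, and a subsequence converges weakly to a constant. For every $\delta>0$, the integral of $|\tau(u_i)|^2$ over any four-dimensional slice $\{|x|<\delta\}$ equals
$$\kappa_0+8\pi^2\alpha_i^2\log(\delta/\lambda_i)+o(1)=\kappa+o(1).$$
This gives the limit measure.

Finally, consider a blow-up at scale $r_i$. By \eqref{dec}, its limit is constant unless $r_i$ is comparable to $\lambda_i$ and the centres stay within $O(\lambda_i)$ of $\{x=0\}$. In that case the limit is a translated and dilated copy of the map $u_\alpha$ with $\alpha=0$. That map has rank $5$ on $\{|x|<1\}$, so it is not a function of four variables. This proves ii).\fin

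\section{A Poho\v{z}aev identity and a Liouville lemma}\label{s7}

Fix $\theta\in C_c^\infty(B_2)$ with $\theta=1$ on $B_1$, and let $\partial_\theta$ denote the derivative along the vector field $\theta x$. For coefficients $\mathcal A$, define
$$\cP_{\mathcal A}(w)=\int_{B_2\setminus B_1}\mathcal A\big(Dw,[D,\partial_\theta]w\big)-\tfrac12\mathcal A(Dw,Dw)\dv(\theta x).$$
The commutator involves only the derivatives of $w$ of order between $1$ and $m$.

\begin{lemma}\label{poh}
Let $u$ be a $\rho$-solution in $B_2$ with $\int_{B_2}e(u)\le\Lambda'$, and let $\mathcal A=A(x_0+\rho x,u)$. Then
$$|\cP_{\mathcal A}(u)|\lesssim\rho+[u]^3_{B_2\setminus B_1}.$$
\end{lemma}

\pf{lemma \ref{poh}}
By lemma \ref{boot}, $\partial_\theta u$ can be used as a test function in \eqref{EL}. The chain rule and one integration by parts give
$$\int\sum_{j=1}^m\frac{\partial L^\rho}{\partial(\nabla^ju)}\cdot[\nabla^j,\partial_\theta]u-L^\rho\dv(\theta x)-\theta x\cdot\partial_xL^\rho=\int f\cdot\partial_\theta u ,$$
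where $\partial_x$ acts only on the explicit dependence on $x$. The right side, the term with $\partial_xL^\rho$, and the monomials of weight less than $n$ all contribute $O(\rho)$. In $B_1$ we have $[\nabla^j,\partial_\theta]=j\nabla^j$ and $\dv(\theta x)=n$, so the monomials of weight $n$ cancel there by Euler's identity. In $B_2\setminus B_1$ the principal part gives $\cP_{\mathcal A}(u)$, and the other monomials of weight $n$ have at least three factors.\fin

\begin{lemma}\label{liou}
Let $A_0=A(X_0)$ and let $w$ solve $D^*A_0Dw=0$ in $\R^n\setminus\{0\}$. Suppose that $[w]_{B_{2s}\setminus B_s}\le\max(s^{1/2},s^{-1/2})$ for all $s>0$, and that $\cP_{A_0}(w)=0$. Then $w$ is constant.
\end{lemma}

\pf{lemma \ref{liou}}
Interior estimates give $|w|\le C(|x|^{-1/2}+|x|^{1/2})$. So $D^*A_0Dw$ is a distribution on $\R^n$ supported at the origin. Its value on $\zeta(\cdot/s)$ is $O(s^{-1/2})$ as $s\to0$, hence it equals $b\,\delta_0$ for some $b\in\R^k$.

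Write $M=M(X_0)$. By \eqref{null} and \eqref{frozen}, the function
$$G(x)=\int_0^\infty\big(H(X_0,x/r)-M\,1_{\{r>1\}}\big)\frac{dr}r$$
is a fundamental solution and satisfies $x\cdot\nabla G=-M$. The difference $w-Gb$ is an entire solution of sublinear growth, so it is constant. We may therefore assume that $w=Gb$.

Then $Dw$ is homogeneous of degree $-m$. Let $J=\int_{\partial B_1}A_0(Dw,Dw)$. The function $\theta w-(\theta w)(\cdot/s)$ is smooth. It equals $w$ on $B_1\setminus B_{2s}$ and $Mb\log(1/s)$ on $B_s$. Testing the equation with it gives
$$J\log(1/s)+O(1)=(b\cdot Mb)\log(1/s),$$
so $J=b\cdot Mb$. Since $\partial_\theta w=-\theta Mb$, we find
$$\cP_{A_0}(w)=\int_{B_2\setminus B_1}A_0(Dw,D\partial_\theta w)-\dv\big(\tfrac12A_0(Dw,Dw)\,\theta x\big)=-b\cdot Mb+\tfrac12J=-\tfrac12\,b\cdot Mb .$$
As $M$ is positive definite, $b=0$.\fin

\end{document}
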